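\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\epsilon}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\pd}{\partial}
\newcommand{\nb}{\nabla}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\sP}{\mathsf P}
\newcommand{\av}[1]{\langle #1\rangle}
\renewcommand{\div}{\mathop{\mathrm{div}}\nolimits}

\begin{document}
\title{Backward self-similar singularities of the\\ Navier-Stokes equations in a cone}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct a cone in $\R^3$ with smooth cross-section in which the unforced Navier-Stokes equations with the no-slip condition have a nonzero backward self-similar solution in the sense of Leray. The solution is bounded by $C/(|x|+\sqrt{-t})$ and blows up at the vertex. Thus the Liouville theorems for Leray's profiles do not extend to cones.
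\end{abstract}

\section{Introduction}

Let $K\subset\R^3$ be an open cone with vertex at the origin. We consider the Navier-Stokes equations
\begin{equation}\label{NS}
\pd_tv-\Delta v+v\cdot\nb v+\nb\pi=0,\quad \nb\cdot v=0\quad\text{in }K\times(-\infty,0),\qquad v|_{\pd K}=0.
\end{equation}
They are preserved by the dilations $v\mapsto\rho v(\rho x,\rho^2t)$, $\rho>0$. A solution fixed by all of them is called \emph{backward self-similar}. It has the form
\begin{equation}\label{ansatz}
v(x,t)=\frac1{\sqrt{-t}}\,U\Big(\frac x{\sqrt{-t}}\Big),\qquad \pi(x,t)=\frac1{-t}\,\Pi\Big(\frac x{\sqrt{-t}}\Big),
\end{equation}
where the profile solves the \emph{Leray equations}
\begin{equation}\label{Leray}
-\Delta U+\tfrac12U+\tfrac12y\cdot\nb U+U\cdot\nb U+\nb\Pi=0,\quad\nb\cdot U=0\quad\text{in }K,\qquad U|_{\pd K}=0.
\end{equation}

Leray \cite{Leray} observed that a nonzero profile would give a singularity. In $\R^3$ there is none in $L^3$, by Ne\v cas, R\r u\v zi\v cka and \v Sver\'ak \cite{NRS}. Tsai \cite{Tsai} excluded profiles in $L^q$, $3<q<\infty$, and solutions with finite local energy; see also \cite{CW}. In particular, every profile in $\R^3$ with the scale invariant bound
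\begin{equation}\label{decay}
|U(y)|\le\frac C{1+|y|}
\end{equation}
vanishes. These proofs use the maximum principle for $\frac12|U|^2+\Pi+\frac12y\cdot U$, a quantity which is not controlled on a no-slip wall. In the half space, $L^3$ profiles are excluded by Seregin \cite{Ser}, and Bradshaw and Tsai \cite[Open Problem 5.3]{BT} asked whether \eqref{decay} forces $U=0$. By contrast, large \emph{forward} self-similar solutions exist both with and without a wall \cite{JS,KT,BT}.

Recent work on the backward problem concerns domains without boundary. Pineau and Vicol \cite{PV} extended the Liouville theorem to rotated profiles with small or large angular speed. Blow-up with a smooth force is constructed in \cite{OAI,LR}. Alp\"oge and Buckmaster \cite{AB} have announced a computer-assisted proof of unforced blow-up through a discretely self-similar solution. None of these singularities has the form \eqref{ansatz}. We show that Leray's ansatz itself succeeds when suitable walls are present.

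\begin{theorem}\label{main}
Every cap of the unit sphere contains a connected open set $G$ with smooth boundary such that, in the cone $K=\{r\sigma:r>0,\ \sigma\in G\}$, the system \eqref{Leray} has a solution $(U,\Pi)\in C^\infty(\overline K\setminus\{0\})$ with $U\ne0$, $\nb U\in L^2(K)$, and \eqref{decay}.
\end{theorem}

\emph{Comments on Theorem \ref{main}}
\begin{itemize}
\item The solution \eqref{ansatz} satisfies $|v|\le C/(|x|+\sqrt{-t})$ and $\|v(t)\|_{L^\infty}=c/\sqrt{-t}$ with $c>0$. Its energy and dissipation are locally finite up to $t=0$, and its only singular point is the vertex at $t=0$. Both theorems of \cite{Tsai} therefore fail in $K$. To our knowledge this is the first singularity of the Navier-Stokes equations, in any domain, of the form \eqref{ansatz} with \eqref{decay}.
\item The set $G$ has finitely many holes, and their number is very large. The question of \cite{BT} for the half space itself remains open. A positive answer must use the shape of the wall, since the statement is false for some cones contained in the half space.
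\end{itemize}

Our cross-section consists of two reservoirs joined by a long periodic channel. For a self-similar solution, moving outward along a ray is the same as moving forward in time. In a narrow cone, \eqref{Leray} therefore reduces to the time dependent \emph{planar} Navier-Stokes equations in the channel, coupled to ordinary differential equations for the radial flux in the reservoirs and their pressure difference. The reduced problem has one free parameter at the vertex and one growing mode at infinity. For Stokes flow the flux in the channel follows the pressure, and the growing mode is always present. To remove it we need a channel in which the flux can reverse against the pressure.

Such a channel is built as a ladder containing ``fuses''. A fuse is a laminated porous medium. It has almost no resistance while the fluid slides between the layers, but an instability eventually pushes the fluid across them and the resistance jumps. The momentum stored in the rungs of the ladder then drives the flux backward. We convert this reversal into an a priori bound for a continuum of forced solutions, and conclude by degree theory.

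The idea of obtaining blow-up from a fluid circuit is due to Tao \cite{Tao}, who realized it for an averaged equation. Porous friction is produced by small holes, following Cioranescu and Murat \cite{CM} and Allaire \cite{All}. Degree theory was applied to forward profiles in \cite{JS,KT}.

\medskip\noindent\emph{Notation.}\quad We use interchangeably the variables
\[
t=-\tau=-e^{-2\xi}.
\]
A dot denotes $\pd_t$, a prime denotes $\pd_\xi=2\tau\pd_t$, and $r*V(t)=\int_0^\infty r(s)V(t-s)\,ds$. The mean of a periodic function is $\av\cdot$. A \emph{continuum} is a compact connected set. We use two standard facts about continua containing $0$ in a normed space. If one contains a point of norm at least $S$, then it has a subcontinuum in the closed ball of radius $S$ joining $0$ to the sphere. If $\mathcal C_k$ are such continua and every sequence $z_k\in\mathcal C_k$ is precompact, then the limit points of these sequences form a continuum.

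\medskip\noindent\emph{Organization.}\quad Section 2 treats the reduced problem for an ideal circuit, and Section 3 realizes the circuit by a planar channel. Section 4 derives the reduced problem from \eqref{Leray}. Theorem \ref{main} is proved in Section 5, using the pointwise bounds of the Appendix.

\section{An auxiliary problem in one variable}

The problem depends on parameters $a\ge1$, $0<\mu<1$ and $\xi_1>0$, to be chosen in Lemma \ref{flip}. Define $\xi_0$ by $\tau(\xi_0)=1/\mu$, and fix $\beta$ with
\begin{equation}\label{beta}
0<\beta\le\tfrac1{50},\qquad \beta+\beta^2<\tfrac1{2a}.
\end{equation}
Let $f(\xi)=f_0(\xi-\xi_1)$, where $f_0$ is a fixed smooth nondecreasing function equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$.

\begin{definition}[Flux laws]
A \emph{flux law} with constants $C_0,\eta$ assigns to each continuous $p$ on $(-\infty,0)$, with $p=O(\tau^{-1/4})$ as $t\to-\infty$, a continuous flux $q=\mathcal Q[p]$ and a locally absolutely continuous energy $E$, such that $E(-\infty)=0$,
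\begin{equation}\label{L1}
q^2\le10E,\qquad\dot E+\mu E\le pq,
\end{equation}
and, with $P=2\tau p$, for $0\le\xi\le\bar\xi\le\xi+1$,
\begin{equation}\label{L2}
\Big|q(\bar\xi)-q(\xi)-2\int_\xi^{\bar\xi}P\Big|\le\eta\cM+C_0\tau(\xi)^{1/4}(\cM+\cM^2),\qquad\cM=\sqrt{E(\xi)}+\int_\xi^{\bar\xi}|P|.
\end{equation}
\end{definition}

Note that $P\,d\xi=p\,dt$. Let $c_j\ge0$ satisfy $\sum_{j\ge1}c_j=1$ and $1-c_1\le\eta<\frac12$, and let $\mu_j>\mu_1=\mu$ for $j\ge2$. The kernel $r(t)=\sum_{j\ge2}c_j(\mu_j-\mu)e^{-\mu_jt}$ is nonnegative, and $\int_0^\infty re^{\mu t}dt\le\eta$. The auxiliary problem is
\begin{equation}\label{loop}
q=\mathcal Q[P/2\tau],\qquad W'+W=q,\qquad V=W+r*V,\qquad a(P+\la f)'=V'+2\mu\tau V.
\end{equation}
Here $V$ is given by the Neumann series. Thus $V\ge0$ on any half line $(-\infty,t]$ on which $W\ge0$. By a \emph{solution} we always mean one with
\[
\la\ge0,\qquad W=o(\tau^{-1/4})\ \text{ as }\xi\to-\infty,\qquad W=O(e^{\beta\xi/2})\ \text{ as }\xi\to+\infty.
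\]
The last two equations in \eqref{loop} are equivalent to
\begin{equation}\label{modes}
W=\sum c_jV_j,\qquad V_j'+2\mu_j\tau V_j=a(P+\la f)',\qquad V_1=V,
\end{equation}
with $V_j$ of at most polynomial growth as $t\to-\infty$. Hence $E_B=\frac1{2a}\sum c_jV_j^2\ge W^2/2a$ satisfies
\begin{equation}\label{EB}
E_B'+\frac{2\tau}a\sum c_j\mu_jV_j^2=(P+\la f)'W.
\end{equation}

Fix $0\le\chi_0\in C_0^\infty(\xi_0-1,\xi_0)$ with integral one, and put $A=\int\chi_0P\,d\xi$. A solution is determined by $(A,W,\la)$. We give these triples the norm
\[
|A|+\|W\|_X+|\la|,\qquad\|W\|_X=\sup_\xi\,(1+e^{\beta\xi})^{-1}|W(\xi)|.
\]

\begin{lemma}[A priori bounds]\label{apriori}
Every solution of \eqref{loop} has the following properties.

(i) For $\xi\le\xi_0$ we have $AP\ge0$, $AW\ge0$ and $|P|+\tau|W|+\tau\sqrt E\le C|A|$. The last bound holds up to $\xi_1$.

(ii) If $\eta\le\eta_0(a,\beta,\mu)$ and the norm of the solution is at most $S$, then
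\[
|P|+|W|+\sqrt E\le C_S(|A|+\la)e^{\beta\xi/2}\qquad(\xi\ge\xi_0).
\]
The constants depend on the law only through $C_0$. If the term $\cM^2$ is absent from \eqref{L2}, then $C_S$ is independent of $S$.
\end{lemma}

\begin{proof}
Put $\mathsf E=E+E_B$ and $\mathcal L=e^\xi(PW-\mathsf E)$. At $-\infty$ we have $V=o(\tau^{-1/4})$ and $P=o(\tau^{3/4})$, so $\mathcal L\to0$. By \eqref{L1} and \eqref{EB},
\[
\mathcal L'\ge e^\xi(2\mu\tau-1)\mathsf E\ge\mu e^{-\xi}\mathsf E\qquad(\xi\le\xi_0).
\]
So $PW>0$ there, except on a possible initial half line on which $\mathsf E=0$ and $P$ is constant. This gives the signs.

Choose $\bar\xi\in(\xi_0-1,\xi_0)$ with $P(\bar\xi)=A$. Then $\mathcal L(\bar\xi)\le CA^2$, so $\int_{-\infty}^{\bar\xi}(W^2+W'^2)\le CA^2$ and $|W|+|V|\le C|A|$ up to $\bar\xi$. If $P\ge0$, then $aP-V$ is nondecreasing, so $P\le CA$ up to $\bar\xi$. The other sign is symmetric. Now \eqref{L1} gives $\sqrt E+|W|\le C|A|/\tau$. Beyond $\bar\xi$,
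\[
\sqrt E+|W|+|V|\le C\Big(|A|+\int_{\bar\xi}^\xi|P|\Big),\qquad|P|\le C\Big(|A|+\sup_{(-\infty,\xi]}|V|\Big)+\la f.
\]
Gronwall's inequality completes (i), and gives (ii) on bounded intervals.

Let $\mathcal N=|A|+\la+\sup_{\xi\ge0}e^{-\beta\xi/2}|W|<\infty$. From \eqref{loop}, $|aP-W|\le C\mathcal N(1+\eta e^{\beta\xi/2})$. Hence $|P|+\sqrt E\le C\mathcal Ne^{\beta\xi/2}$, and in the same way $|P|+\sqrt E\le CSe^{\beta\xi}$. Put $Y=q(\xi_2)+\frac2a\int_{\xi_2}^\xi W$. Summing \eqref{L2} over unit intervals gives, for $\xi\ge\xi_2$,
\[
W'=-W+Y+\mathcal R,\qquad Y'=2W/a,\qquad|\mathcal R|\le C(\eta+o(1))\mathcal Ne^{\beta\xi/2},
\]
where $o(1)\to0$ as $\xi_2\to\infty$, at a rate depending on $C_0$ and $S$. The eigenvalues of this system solve $k(k+1)=2/a$. One is negative and the other exceeds $\beta$. Integrate the first mode forward and the second backward from infinity. We get $\mathcal N\le C(\xi_2)(|A|+\la)+C(\eta+o(1))\mathcal N$, and (ii) follows.
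\end{proof}

We now define the \emph{circuit}. Fix $0\le m_0\in C_0^\infty(0,1)$ with integral one. For small $s>0$ let $m(\theta)$ be the function of period $s^{-2}$ equal to $s^{-1}m_0(s\theta)$ on $[0,s^{-2}]$, so that $\av m=1$. Let $0<R<1$ and $\pd_\mu=\pd_t+\mu$. The unknowns $I(t)$, $J(t)$, $g(t)$ and the periodic function $\om(\theta,t)$ satisfy
\begin{gather}
\pd_\mu(2I-J)+\tfrac12F=p,\qquad\pd_\mu(2J-I)+RJ=p,\qquad4\pd_\mu g+g=F,\qquad q=I+J,\label{circ}\\
\pd_\mu\om+g\om_\theta-\om_{\theta\theta}+m\om=\pd_\mu(I-g)+F,\qquad\av\om=I-g,\qquad F=\av{m\om}.\label{lam}
\end{gather}
With $\tilde\om=\om-\av\om$ and $E=I^2-IJ+J^2+g^2+\frac14\av{\tilde\om^2}$, we have
\begin{gather}
\tfrac12(\pd_t+2\mu)\av{\tilde\om^2}+\av{\om_\theta^2+m\om^2}=(I-g)F,\label{en1}\\
\dot E+2\mu E+RJ^2+\tfrac12g^2+\tfrac12\av{\om_\theta^2+m\om^2}=pq.\label{en2}
\end{gather}
By the usual energy argument there is a unique solution vanishing at $t=-\infty$. It is smooth in $\theta$ and depends continuously on $p$. Since $\dot q=2p-\mu q-\frac12F-RJ$ and $F^2\le\av{m\om^2}$, there is an absolute constant $C_*$ such that
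\begin{equation}\label{L2c}
\Big|q(\bar\xi)-q(\xi)-2\int_\xi^{\bar\xi}P\Big|\le C_*\sqrt{\tau(\xi)}\,\cM\qquad\text{for all }\bar\xi\ge\xi\ge0.
\end{equation}
So the circuit is a flux law. In the rest of this section we consider \eqref{loop} for this law with $c_1=1$, that is, $V=W$. The main result of the section is the following.

\begin{theorem}\label{circuit}
One can choose $R,\xi_1,a,\mu,s$ and $S_1$ so that every continuum of solutions containing $0$ lies in the open ball of radius $S_1$.
\end{theorem}

Put $B=aP-W$, so that $B'=2\mu\tau W-a\la f'$. Also put $\bar E(t)=\int_{-\infty}^te^{-2\mu(t-\bar t)}pq\,d\bar t$, so that $E\le\bar E$.

\begin{lemma}\label{cone}
No solution satisfies, at some $\xi\ge0$ and for some $k>0$,
\begin{equation}\label{N}
q<-k,\qquad W<-k,\qquad B<k/4,\qquad C_*^2\tau\bar E<k^2/16,\qquad C_*^2\tau<1.
\end{equation}
\end{lemma}

\begin{proof}
Let $Y$ be the integral of $|P|$ from that point on. As long as $q\le-k/2$, we have $W\le-k/2$, hence $B\le k/4$ and $aP\le W/2$. Then \eqref{L2c} gives $q\le-\frac34k-Y$. These inequalities therefore persist, and $Y'\ge|W|/2a$, $|W|'+|W|\ge Y$. By comparison $|W|\ge ce^{k_0\xi}$, where $k_0+k_0^2=1/2a$. This is impossible, since $k_0>\beta$.
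\end{proof}

A \emph{reduced solution} is a solution on $(-\infty,\xi_1]$ of \eqref{loop} and \eqref{circ}, with $A=1$ and $I,J,g,W=O(1/\tau)$, in which \eqref{lam} is replaced by
\[
F=\kappa(t)(I-g),\qquad\kappa\text{ measurable with values in }\{0,1\}.
\]
It satisfies \eqref{L1} with $E=I^2-IJ+J^2+g^2$, so Lemma \ref{apriori}(i) applies to it. The next lemma describes the flux reversal. Write $t_1=t(\xi_1)$.

\begin{lemma}\label{flip}
There are $t_*<0$ and $R$ such that the following holds if first $\xi_1$, then $a$, and then $1/\mu$ are taken large. Let a reduced solution have $\kappa=0$ for $t<t_*$. Then $I>0$ on $(-\infty,t_*]$. If $\kappa=1$ for $t>t_*$, then $I>0$ up to $t_1$ and \eqref{N} holds at $\xi_1$. If $\kappa=0$ for $t>t_*$, then \eqref{N} holds at $\xi_1$ for the negative of the solution.
\end{lemma}

\begin{proof}
Consider \eqref{circ} with $p=\mu=0$, $\kappa=1$ and $(I,J,g)(t_*)=(1,0,0)$. If $R=0$, then $2J-I=-1$ and
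\[
3\dot I=g-I,\qquad4\dot g=I-2g,\qquad q=\tfrac32I-\tfrac12.
\]
Here $I$ is positive and decays exponentially, so $q\to-\frac12$ as $t-t_*\to\infty$. We can thus fix $t_*$, and then a small $R>0$, such that this \emph{reference solution} has $I>0$ on $[t_*,0]$ and final flux $q_*<0$ at $t=0$.

Now take a reduced solution. For $t\le t_*$ we have $g=0$, and with $\Phi=2I-J$,
\[
\pd_\mu\Phi=p,\qquad3\pd_\mu J+2RJ=3p,\qquad q=\tfrac12\Phi+\tfrac32J.
\]
As long as $P\ge0$, the functions $\Phi,J,W$ are nonnegative and $B$ increases from $B(-\infty)\ge0$. So $aP=B+W$ stays nonnegative up to $t_*$. It cannot vanish on a half line, since Gronwall's inequality would then give $A=0$. Hence $I>0$.

The equations are linear, so we may normalize by $\sup_{t\le t_*}q=1$. Then $0\le W\le1$ and $B(t)\ge B(t_*)-\mu\tau$. Integrating over $|t_*|\le\tau\le\mu^{-1/2}$ gives
\[
2\ge\Phi(t_*)\ge\frac{B(t_*)-\sqrt\mu}{2ea}\,\log\frac1{|t_*|\sqrt\mu}.
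\]
Thus $B(t_*)\to0$ as $\mu\to0$ with $a$ fixed. For small $\mu$ it follows that $P\le2/a$ and $J\le C/(a\tau)$ up to $t_*$. Also $\Phi\le1/a$ for $\tau\ge1/\mu$, and $\Phi\le e\Phi(t_*)$ for $|t_*|\le\tau\le1/\mu$. Since $\sup\Phi\ge2-C/a$, we get $I(t_*)\ge1/3$ for large $a$.

Normalize again, now by $I(t_*)=1$. At $t_*$ we have $0\le W\le3$, $J=O(1/a)$, $\bar E=1+O(1/a)$, and $B$ is as small as we wish. Let $k=\frac12\min(1,|q_*|)$. If $q$ is the flux of the reference solution, then every solution of $W'+W=q$ with $0\le W(t_*)\le3$ tends to $q_*$ as $\xi\to\infty$, uniformly. For all large $\xi_1$ we thus have $q,W<-k$ and $32C_*^2\tau<k^2$ at $\xi_1$. On $[t_*,t_1]$ the actual pressure is $P=(B+W)/a=O(1/a)$. Continuous dependence proves the claim for $\kappa=1$. For $\kappa=0$ compare in the same way with the constant solution $(I,J,g)=(1,0,0)$, for which $q=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{circuit}]
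\emph{Step 1. A bound for $\la$.} Suppose $|A|/\la\to0$ along a sequence of solutions, and divide them by $\la$. By Lemma \ref{apriori}(i) all quantities are $o(1)$ at $\xi_1$. On $[\xi_1,\xi_1+1]$, \eqref{loop}, \eqref{L1} and \eqref{L2c} give, with absolute constants,
\[
P=-f+O(1/a)+o(1),\qquad q=-2\int_{\xi_1}^\xi f+O(1/a+e^{-\xi_1})+o(1).
\]
Moreover $\bar E=O(1)$ and $B(\xi_1+1)=-a+O(1)$. If $\xi_1$ and $a$ are large, \eqref{N} holds at $\xi_1+1$, a contradiction. Fix $R,\xi_1,a,\mu$ so that this argument and Lemma \ref{flip} apply. Then $\la\le C|A|$. By Lemma \ref{apriori}(ii) it remains to bound $A$.

\emph{Step 2. Limits of solutions.} Take a sequence of solutions with $A\ne0$, allowing $s$ to vary. Put $\sigma=|A|s^2$ and divide the solutions by $|A|$. The transport term in \eqref{lam} becomes $\sigma s^{-2}g\om_\theta$. For $t\le t_1$, Lemma \ref{apriori}(i) and \eqref{en2} show that the right side of the equation for $\om$ is $O(1/\tau)$ in $L^2(t-1,t)$. The maximum principle then gives $|F|\le\|\om\|_{L^\infty}\le C/\tau$, uniformly in $s$ and $\sigma$. Along a subsequence, $I,J,g,W,P,\bar E$ converge locally uniformly on $(-\infty,t_1]$, and $F$ converges weakly$^*$.

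(a) \emph{If $s\to0$ and $\sigma$ is bounded, then $F=g=0$ in the limit.} Test \eqref{lam} with a cutoff $\chi(\theta)$ equal to $1$ on the support of $m$, with $\av\chi\le Cs$, $\av{|\chi_\theta|}\le Cs^2$ and $\av{|\chi_{\theta\theta}|}\le Cs^3$. In the limit $|F|\le C|g|/\tau$. Then $4\pd_\mu g+g=F$ and $g(-\infty)=0$ force $g=0$.

(b) \emph{If $\sigma\to\infty$, then $F=(I-g)1_{\{g\ne0\}}$ in the limit.} Test \eqref{lam} with $s^2\int_0^\theta(m-1)$, which is periodic and bounded by $1$, and divide by $\sigma$. We find that $g(F-\av\om)\to0$ in distributions. On $\{g=0\}$ the equation for $g$ gives $F=0$ almost everywhere.

(c) \emph{If $\sigma\to\infty$ with $s$ fixed, then the limit $g$ vanishes on no half line $(-\infty,t]$.} Otherwise $F=0$ there. Integrate \eqref{en1} and use $\av{\om_\theta^2+m\om^2}\ge c_s(I-g)^2$. In the limit $I=0$ on the half line, so $J=P=W=0$ there. Gronwall's inequality contradicts $|A|=1$.

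\emph{Step 3. The moment at which the fuse blows.} Put $\Gamma=\sup_{t\le t_*}|g|/|A|$. We claim that there is $\Gamma_0>0$ such that every reduced solution with $\kappa=1_{\{g\ne0\}}$ and $0<\Gamma\le\Gamma_0$ has $g=0$ for $t\le t_*-1$, and satisfies \eqref{N} at $\xi_1$.

First, $I>0$ for $\tau\ge\tau_2$, with $\tau_2$ the same for all reduced solutions. Indeed $2a\tau p=B+W$, where $B\ge0$ is nondecreasing and $0\le W(t)\le C\sup_{(-\infty,t]}p$. So $0<\sup_{(-\infty,t]}p\le2p(t)$ for large $\tau$. Let $\mathcal K=\frac R2(\pd_\mu+\frac R2)^{-1}$ and $Y=\mathcal KI$. Eliminating $J$ from \eqref{circ} gives
\begin{gather*}
\tfrac32\pd_\mu I+\tfrac R4(I-Y)+\tfrac\kappa2(I-g)=\tfrac32p-\tfrac12\mathcal Kp>0,\\
\pd_\mu Y+\tfrac R2(Y-I)=0,\qquad4\pd_\mu g+g+\kappa(g-I)=0.
\end{gather*}
The maximum principle for this cooperative system gives $I>0$.

Now let $\Gamma\to0$ along a sequence as in the claim. A subsequence converges on $(-\infty,t_*]$ to a solution with $F=g=0$, to which Lemma \ref{flip} applies. So eventually $I>0$ on $(-\infty,t_*]$ and $I\ge c>0$ on $[t_*-1,t_*]$. On $\{g\ne0\}$ we have $4\pd_\mu g+2g=I$. Hence $g\ge0$, and once positive $g$ stays positive as long as $I$ does. If it becomes positive at $t_0\ge-\infty$, then $\Gamma\ge c\min(1,t_*-t_0)$, so $t_0\to t_*$. After $t_*$ the solutions follow the linear system with $\kappa=1$ as long as $I>0$. By Lemma \ref{flip} and continuous dependence, they do so up to $t_1$ and satisfy \eqref{N} there. This proves the claim.

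\emph{Step 4. Conclusion.} For small $s$, the solutions of \eqref{loop} have three properties.
\begin{enumerate}
\item None has $A=-1$. This follows from (a) and Lemmas \ref{flip} and \ref{cone}.
\item Those with $A=1$ have $\Gamma<\Gamma_0$, by (a).
\item None has $A\ge1$ and $\Gamma=\Gamma_0$. Along a sequence of such solutions with $s\to0$, (a) would force $\sigma\to\infty$. Then (b) and Step 3 would give \eqref{N}, contrary to Lemma \ref{cone}.
\end{enumerate}
Fix such an $s$. By (b), (c) and Step 3, there is $A_0\ge1$ such that $\Gamma>\Gamma_0$ whenever $A\ge A_0$. On a continuum of solutions containing $0$, the set $\{A\ge1,\ \Gamma\ge\Gamma_0\}$ is open and closed and misses $0$, so it is empty. Hence $-1<A<A_0$ on the continuum.
\end{proof}

\section{Periodic channels in the plane}

The parameters of Theorem \ref{circuit} are now fixed. A \emph{channel} is a smooth domain $\cD\subset\R^2$, bounded in $x_2$ and $\ell$-periodic in $x_1$, together with a constant $c_0>0$. In this section $(u,z)$ is $c_0^{-1}$ times the integral of $u\cdot z$ over a period, and $\|\cdot\|$ is the corresponding norm. Given $p$, let $u$ be the unique periodic solution vanishing at $t=-\infty$ of
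\begin{equation}\label{planar}
\pd_tu-\Delta u+u\cdot\nb u+\nb\pi=p(t)e_1,\qquad\div u=0,\qquad u|_{\pd\cD}=0,
\end{equation}
with $\pi$ periodic. It is a strong solution, and $\|\nb u(t)\|\to0$ as $t\to-\infty$. The \emph{Navier-Stokes law} of $\cD$ is $q=(u,e_1)$, $E=\frac12\|u\|^2$. The \emph{Stokes law} is obtained by omitting $u\cdot\nb u$. Let $h$ be the Helmholtz projection of $e_1$, and put $\gamma=\|h\|^2$.

A \emph{reservoir medium} is the plane with a square lattice of small equal discs removed, such that the first periodic Dirichlet eigenvalue of $-\Delta$ is $\mu$. Expand $1=\sum c_j\zeta_j$ in periodic Dirichlet eigenfunctions with distinct eigenvalues $\mu_j$ and $\av{\zeta_j}=1$, means being taken over the fluid part. Then $c_j=1/\av{\zeta_j^2}$ and $\sum c_j=1$. This defines the kernel $r$ in \eqref{loop}.

\begin{theorem}\label{channel}
There are a channel with $\gamma>3/2$ and a reservoir medium with the following properties. Both laws of the channel are flux laws, and $1-c_1\le\eta\le\eta_0$. For the Navier-Stokes law, every continuum of solutions of \eqref{loop} containing $0$ lies in the open ball of radius $S_1$.
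\end{theorem}

We need Allaire's theorem \cite{All} with a variable coefficient, and include the short proof.

\begin{lemma}\label{holes}
Let $\Omega$ be a channel and let $\mathfrak m\ge\mu$ be bounded, periodic and piecewise continuous. Take a periodic square grid of mesh $d$. From each cell whose double lies in $\Omega$, with centre $x_j$, remove the concentric disc of radius $\frac d2e^{-\ell_j}$, where $\ell_j=4\pi/(\mathfrak m(x_j)d^2)$. As $d\to0$, the solution operator of the steady Stokes system in the perforated channel converges, in the norm of operators from $L^2$ to $L^4$, to that of $-\Delta u+\mathfrak mu+\nb\pi=F$, $\div u=0$, $u|_{\pd\Omega}=0$.
\end{lemma}

\begin{proof}
By compactness it suffices to identify the weak $H^2$ limit $\Psi$ of the stream functions $\Psi_d$ corresponding to weakly convergent forces. They are constant on each disc. Let $\varphi$ be smooth, periodic, and locally constant near $\pd\Omega$. With $\rho=|x-x_j|$, let $\chi_j$ equal $1$ on the disc, $0$ for $\rho\ge d/2$, and $\ell_j^{-1}\log(d/2\rho)$ on the annulus $T_j$ in between. Smooth it in the first and last dyadic pieces of $T_j$. Then $\varphi_d=\varphi-\sum\chi_j(\varphi-\varphi(x_j))$ is an admissible test function and tends to $\varphi$ in $H^1$. With $a_j=\nb\varphi(x_j)$,
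\[
\Delta\varphi_d=\Delta\varphi+\sum_j\frac{2a_j\cdot(x-x_j)}{\ell_j\rho^2}1_{T_j}+o(1)\quad\text{in }L^2,
\]
because $\sum\ell_j^{-2}\to0$. By Green's formula, $\int_{T_j}\Delta\Psi_d\,(x-x_j)\rho^{-2}$ is $2\pi$ times the mean of $\nb\Psi_d$ on the circle $\rho=d/2$. This mean differs from the mean over the cell by at most $C\|\nb^2\Psi_d\|_{L^2(\text{cell})}$. Therefore $\int\Delta\Psi_d\Delta\varphi_d\to\int(\Delta\Psi\Delta\varphi+\mathfrak m\nb\Psi\cdot\nb\varphi)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{channel}]
\emph{Step 1. The ladder.} For a large integer $n$ put $L=n^3$, $H=n^2$, $\ell=2L$ and $c_0=2LH$. Let $\Omega_n$ be the union of the rails $\R\times(0,H)$ and $\R\times(L,L+H)$ and the rungs $(kL,kL+H)\times(0,L+H)$, $k\in\mathbb Z$, with corners rounded at unit scale. The segments of a rail between rungs are alternately \emph{fuses} and \emph{resistors}, and a fuse on one rail faces a resistor on the other. Divide each fuse into oblique bands $jn<x_1+x_2<(j+1)n$. Given a solution of the circuit, define a friction and a velocity as follows.
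\[
\begin{array}{l|l|l}
&\mathfrak m&\text{velocity}\\\hline
\text{rungs}&\mu&\pm(I-J)e_2\\
\text{resistors}&\mu+R&Je_1\\
\text{fuses, even bands}&\mu+m(x_2)&(\om(x_2,t),\,g)\\
\text{fuses, odd bands}&\mu&(I+g,\,-g)
\end{array}
\]
Rungs are oriented from the end of one fuse to the start of the next, so the fluxes balance at each junction. In the junctions $\mathfrak m=\mu$. In a fuse the stream function is $Ix_2$, plus a zigzag function of $x_1+x_2$, plus a periodic primitive of $\tilde\om$ in the even bands.

We compute $\pd_tu-\Delta u+u\cdot\nb u+\mathfrak mu$ in each piece. By \eqref{lam} and the equation for $g$, in a fuse it equals
\[
(\pd_\mu I+\tfrac12F,\ \tfrac12g)\pm(\pd_\mu g+\tfrac12g)(1,1),
\]
with the upper sign and the additional term $(m(x_2)-1)ge_2$ in the even bands. The oscillating terms are gradients of a zigzag function of $x_1+x_2$ and of a periodic function of $x_2$. The term $\frac12ge_2$ is the gradient of a function of size $O(H)$. After subtracting $pe_1$, the remaining force along the segment is, by \eqref{circ}, $-\pd_\mu(I-J)$ in fuses and $\pd_\mu(I-J)$ in resistors and rungs. It is balanced by a periodic pressure which is linear along each segment and takes only two values at the junctions. In the rungs, $pe_1$ is again the gradient of a function of size $O(H)$.

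Patch these stream functions and pressures together. Terms of size $O(1)$, $O(n)$ and $O(H)$ are cut off, or interpolated, over distances $1$, $n$ and $H$ respectively. The corners of the zigzag stream function are smoothed at unit scale, and the velocity is brought to zero within unit distance of the walls. We obtain a periodic divergence free field $\tilde u$ vanishing on $\pd\Omega_n$. The fields $\tilde u$ and $\pd_t\tilde u$ are bounded in $C^2_x$ uniformly in $n$, and so is the size of the pressure gradient. The modifications occupy a fraction $O(1/n)$ of the area. If $p=O(1/\tau)$ at $-\infty$, all these bounds are $O(1/\tau)$ on each half line $(-\infty,\bar t]$, $\bar t<0$. Hence, on such a half line,
\begin{equation}\label{resid}
\|\pd_t\tilde u-\Delta\tilde u+\tilde u\cdot\nb\tilde u+\mathfrak m\tilde u+\nb\tilde\pi-pe_1\|+|(\tilde u,e_1)-I-J|\le Cn^{-1/2}/\tau.
\end{equation}

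\emph{Step 2. The channel.} Let $\cD_n$ be obtained from $\Omega_n$ by Lemma \ref{holes}. We take $d$ so small that the two solution operators differ by at most $1/n$, as maps from $(L^2,\|\cdot\|)$ to $L^2\cap L^4$ of a period with its unnormalized norm. For large $n$, divergence free fields vanishing on $\pd\cD_n$ then satisfy $\|\nb z\|^2\ge\frac\mu2\|z\|^2$. This gives \eqref{L1}.

For a divergence free field $\tilde u$ vanishing on $\pd\Omega_n$, let $\tilde u^*$ be the Stokes flow in $\cD_n$ with force $(-\Delta+\mathfrak m)\tilde u$. Then $\tilde u^*-\tilde u=O(\|\tilde u\|_{C^2}/n)$ in $L^2\cap L^4$, and $\|\nb\tilde u^*\|\le C\|\tilde u\|_{C^2}$. By Ladyzhenskaya's inequality,
\begin{equation}\label{tri}
|(z\cdot\nb z,\tilde u^*)|\le C\|\tilde u\|_{C^2}\|z\|^{1/2}\|\nb z\|^{3/2},
\end{equation}
with $C$ independent of $n$.

Apply this first to a shear flow $\tilde h$ supported in the rails and equal to $e_1$ except within unit distance of their edges. Since $e_1-\tilde h$ is a periodic gradient up to $o(1)$, we have $\|h-\tilde h^*\|\to0$ and $\gamma\to2$. Test \eqref{planar} with $\tilde h^*$. Using \eqref{tri} and $\sup\|u\|^2+\int\|\nb u\|^2dt\le C\cM^2$, we get \eqref{L2} for both laws, with $C_0$ independent of $n$ and $\eta\to0$.

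Next let $p_n\to p$ locally uniformly, with $|p_n|\le C/\tau$ near $-\infty$. Let $u_n$ solve \eqref{planar} in $\cD_n$ with force $p_n$, and let $\tilde u$ be the field of Step 1 for $p$. By \eqref{resid}, $\tilde u^*$ solves the same equation up to an error which is $o(1)+O(|p_n-p|)$ in the norm dual to $\|\nb\cdot\|$. So $z=u_n-\tilde u^*$ satisfies, on each $(-\infty,\bar t]$,
\[
\pd_t\|z\|^2\le(C\tau^{-4}-\mu/4)\|z\|^2+o(1).
\]
Thus $z\to0$, and the flux of $u_n$ converges locally uniformly to that of the circuit.

\emph{Step 3. Conclusion.} For the reservoir medium take the lattice of mesh $1/n$, and choose the radius by continuity so that $\mu_1=\mu$. The Poincar\'e-Wirtinger inequality on a cell gives $c_1\to1$, so $r\to0$ in $L^1$.

Suppose that for infinitely many $n$ a continuum of solutions joins $0$ to the sphere of radius $S_1$. We may assume that it lies in the closed ball. By Lemma \ref{apriori} and the Arzel\`a-Ascoli theorem, any sequence of points of these continua is precompact, and along convergent subsequences $P$ converges locally uniformly. By Step 2 the limits are solutions for the circuit. They form a continuum which contradicts Theorem \ref{circuit}.
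\end{proof}

\section{The Leray equations in a narrow cone}

Fix the channel and the reservoir medium of Theorem \ref{channel}. Constants may depend on them, but not on the large integer $N$.

Take $N$ consecutive periods of the channel, centred at the origin. Join each end, by a fixed smooth junction, to the middle of a side of a square piece of the reservoir medium. The two squares, $\Sigma_+$ on the left and $\Sigma_-$ on the right, are mirror images. They consist of whole cells, have rounded corners, and have side $M\asymp e^{\sqrt N}$. Define $\e$ by
\[
\e^2|\Sigma_+|N\ell^2=2ac_0.
\]
Then $\e M\asymp N^{-1/2}$, and $\e$ is smaller than any power of $1/N$. Let $\Sigma$ be the image of this planar domain under inverse stereographic projection onto the sphere of radius $1/\e$. The conformal factor is $1+O(1/N)$, and we keep the planar coordinates. Our cone $K$ is the cone over $\Sigma$. Its cross-section $G=\e\Sigma$ lies in a cap of radius $O(N^{-1/2})$.

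From now on $(\cdot,\cdot)$, $\|\cdot\|$ and $\|\cdot\|_{H^1}$ refer to the measure $(c_0N)^{-1}dS$ on $\Sigma$, and $\nb$ is the tangential gradient. Let $[Z]$ be the supremum of the unnormalized $H^1$ norms of $Z$ on unit balls. The boundary is uniformly smooth, and every point is within bounded distance of it. So for $z\in H^1_0(\Sigma)$,
\begin{equation}\label{lady}
\|z\|\le C\|\nb z\|,\qquad|(z\otimes z,\nb Z)|\le C[Z]\,\|z\|\,\|\nb z\|.
\end{equation}
Let $e_0$ equal $\pm N\ell/2$ on $\Sigma_\pm$, with $\nb e_0=-h$ in the channel and $\nb e_0$ bounded in the junctions. Then $\e^2\|e_0\|^2\to a$ and $\|\nb e_0\|^2\to\gamma$. We write $\Delta^{-1}$ for the inverse Neumann Laplacian on functions of mean zero.

\begin{lemma}[The cross-section]\label{geom}
(i) Let $\e^2\Lambda_1\le\e^2\Lambda_2$ be the first two positive Neumann eigenvalues. Then $\Lambda_1\to\gamma/a$ and $\Lambda_2\ge N/C$. There is an eigenfunction $e$ for $\e^2\Lambda_1$ with $\|\nb(e-e_0)\|+\e\|e-e_0\|\to0$.

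(ii) If $Z=\nb\Delta^{-1}g$, then $\|Z\|_{H^1}+[Z]\le C(\|Z\|+N^C\|g\|)$.

(iii) Let $\zeta^0$ be a smooth periodic divergence free field in $\cD$, vanishing on $\pd\cD$, with flux $q=1$. There is $\zeta\in H^1_0(\Sigma)$ with the same stream function in the channel, such that $[\zeta]\le C$, the part of $\|\zeta\|_{H^1}$ outside the channel tends to zero, and
\[
\div\zeta=g_0:=\frac{c_0}{\ell|\Sigma_+|}(1_{\Sigma_+}-1_{\Sigma_-}).
\]
Moreover $\|g_0\|\le C\e$ and $(e,g_0)\to1$.
\end{lemma}

\begin{proof}
Functions extend into the discs with local control of the Dirichlet integral. Hence squares and annuli in the reservoirs satisfy scale invariant Poincar\'e inequalities.

(i) Let $\varphi_\pm$ be the means of $\varphi$ on $\Sigma_\pm$. If both vanish, then $\|\varphi\|\le CM\|\nb\varphi\|$. This gives $\Lambda_2\ge N/C$. A chain of dyadic half annuli shows that $\varphi_\pm$ differs from the mean over the adjacent junction by at most $C\sqrt{N\log M}\,\|\nb\varphi\|$. The flux of $h$ through a section of the channel is $c_0\gamma/\ell$. Since $\log M=o(N)$, for $\varphi$ of mean zero we obtain
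\[
(\nb e_0,\nb\varphi)=\frac\gamma{N\ell}(\varphi_+-\varphi_-)+o(1)\|\nb\varphi\|=\frac\gamma a\,\e^2(e_0,\varphi)+o(1)\|\nb\varphi\|.
\]
Expanding $e_0$ in eigenfunctions proves (i).

(ii) By local elliptic regularity it suffices to bound $\int|Z|^2$ on a unit ball. Write $Z=\nb\varphi$. Surround the ball by increasing sets $\Omega_j$, $0\le j\le J=O(\log N)$. Each step adds one period in each direction along the channel and doubles the size in a reservoir. A bounded number of readjustments are made when a side or the junction is reached. Put $E_j=\int_{\Omega_j}|Z|^2$.

Let $\chi$ be a cutoff between $\Omega_j$ and $\Omega_{j+1}$. Its gradient is supported on at most two connected sets, each a period of the channel or an annular region. If there are two, one of them lies in the channel, and the means of $\varphi$ on them differ by at most $C\sqrt{(j+1)E_{j+1}}$. The flux of $Z$ through a section of the channel is constant up to $CN\|g\|$. Averaging over the $N$ periods bounds it by $\Phi=C(\|Z\|+N\|g\|)$. Test $\Delta\varphi=g$ with $\chi(\varphi-\bar\varphi)$, where $\bar\varphi$ is the mean on the annular region, or on either set if there is no such region. Young's inequality gives
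\[
E_j\le C(E_{j+1}-E_j)+\tfrac12E_{j+1}+C(j+1)\Phi^2+C8^jN\|g\|^2.
\]
Adding $CE_j$ to both sides, we get the same inequality with a factor $\vartheta<1$ in front of $E_{j+1}$ in place of the first two terms. Iterate up to $J$ with $\vartheta^J\le1/N$, and use $E_J\le CN\|Z\|^2$.

(iii) Cut off $\zeta^0$ in the junctions. The missing divergence is a telescoping sum of $O(\log M)$ functions of mean zero. Each has size $O(\rho^{-2})$ and lives on two consecutive dyadic half annuli of radius $\rho$, the first of which includes the junction. The Neumann problem on this set represents it as the divergence of a field with $L^2$ norm $O(1)$ and zero normal trace. A partition of unity at unit scale and Bogovskii's operator \cite{Bog} replace this field by one with $H^1_0$ norm $O(1)$. These norms are unnormalized, and $\log M=o(N)$. The last two assertions follow from (i).
\end{proof}

We also need a Hopf-type boundary corrector which is bounded on $L^2$.

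\begin{lemma}\label{corrector}
For small $b$ there is a linear operator $C_b$ such that $C_bZ$ is divergence free, is supported within distance $b$ of $\pd\Sigma$, and satisfies $\|C_bZ\|+\|b\,\pd_bC_bZ\|\le C\|Z\|$. If $Z\in H^1$ is tangent to $\pd\Sigma$, then $Z-C_bZ\in H^1_0$, and for $z\in H^1_0$,
\[
\|\nb C_bZ\|\le Cb^{-1/2}\|Z\|_{H^1},\qquad|(z\otimes z,\nb C_bZ)|\le Cb^{1/2}[Z]\,\|\nb z\|^2.
\]
\end{lemma}

\begin{proof}
Let $(s,n)$ be the arclength along and the distance to $\pd\Sigma$, and let $Z_s$ be the tangential component of $Z$. Fix a smooth probability density $\varrho$ supported in $(-1,1)\times(1,2)$, and a cutoff $\chi$ supported in $[0,1)$ and equal to $1$ near $0$. With the appropriate orientation, let $C_bZ$ have the stream function
\[
n\,\chi(n/b)\iint\varrho(s_1,n_1)\,Z_s(s+ns_1,nn_1)\,ds_1dn_1.
\]
Then $|C_bZ|+|b\,\pd_bC_bZ|$ is bounded by the average of $|Z|$ over the corresponding box, and $|\nb C_bZ|$ by that of $|\nb Z|+|Z|/b$. These averages are bounded on $L^2$. In the layer $n<2b$, the $L^2$ norm of $Z$ is at most $Cb^{1/2}\|Z\|_{H^1}$, and this also holds locally. Finally, on the part of the layer in a unit ball, $\|z\|_{L^4}^2\le Cb\|\nb z\|_{L^2}^2$.
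\end{proof}

We now rewrite \eqref{Leray} on $\Sigma\times\R$. Put
\[
u(x,\xi)=e^\xi U(e^\xi x)=u_T+we_r,\qquad\sP(x,\xi)=2\Pi(e^\xi x),
\]
with $u_T$ tangent to the sphere. Thus $u$ is the restriction of $v(\cdot,t)$ to $\Sigma$. Let
\[
Du=\nb u+\e(u'-u)\otimes e_r,\qquad D_*\varphi=\nb\varphi+\e(\varphi'-2\varphi)\otimes e_r.
\]
Testing \eqref{Leray} with $e^{-2\xi}\varphi$, where $\varphi=\varphi_T+\varphi_re_r$, gives the case $\kappa=1$, $\la=0$ of the system
\begin{gather}
\div u_T+\e(w'+w)=0,\label{div}\\
\int\Big[(u',\varphi)+2\tau(Du-\kappa u\otimes u,D_*\varphi)-(\sP,\div\varphi_T+\e\varphi_r')+\la\e f'(e,\varphi_r)\Big]d\xi=0.\label{weak}
\end{gather}
We have added a constant $\kappa\in[0,1]$ and a radial force of strength $\la\ge0$. A \emph{truncated solution} is a field $u\in H^1_0(\Sigma\times(-T,T))$, extended by zero, with a pressure $\sP\in L^2$, which satisfies \eqref{div}, and \eqref{weak} for all $\varphi\in H^1_0(\Sigma\times(-T,T))$. We associate with it
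\begin{gather*}
W=-\e(w,e),\qquad q=-(u_T,\nb e),\qquad P=(\sP,e)/\|e\|^2,\qquad A=\int\chi_0P\,d\xi,\\
\cE=\|u\|^2+\tau\|Du\|^2,\qquad S^2=\la^2+\int\min(e^\xi,e^{-2\beta\xi})\,\cE\,d\xi.
\end{gather*}
By \eqref{div}, $W'+W=q$. Also $|W|+|q|\le C\|u\|$.

The function $w$ has mean zero on $\Sigma$. Let $w^\perp$ be its part orthogonal to $e$. We use two versions of a correction $Z$:
\[
\iota=0:\ \ Z=\e\nb\Delta^{-1}w,\ \ \delta=1;\qquad\qquad\iota=1:\ \ Z=\e\nb\Delta^{-1}w^\perp,\ \ \delta=N^{-1/2}.
\]
Let $Q$ be the orthogonal projection onto gradients if $\iota=0$, and onto gradients orthogonal to $\nb e$ if $\iota=1$. By \eqref{div} and Lemma \ref{geom},
\begin{equation}\label{Z}
Z'+Z=-Qu_T,\qquad\|Z\|_{H^1}\le C\delta\|w\|,\qquad\|Z'\|\le C\|u\|.
\end{equation}

\begin{lemma}[Weighted energy identity]\label{energy}
Let $\phi(\xi)$ be smooth, and suppose that $\psi=\phi'-\phi$ vanishes for $\xi\le\xi_-$. For a truncated solution with $S\le S_0$,
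\begin{multline}\label{wen}
\Big|\int\Big[-\tfrac12\phi'\|u\|^2+2\tau\phi\|Du\|^2-\psi\|Z'\|^2+\tfrac12(\psi''-\psi')\|Z\|^2+\iota\psi PW-\la\phi f'W\Big]d\xi\Big|\\
\le C(S_0,\xi_-)\,\delta^{1/2}\int(|\psi|+|\psi'|)\,e^{-\xi/7}\cE\,d\xi.
\end{multline}
\end{lemma}

\begin{proof}
Take $\varphi=\phi u-\psi(Z-C_bZ)$ in \eqref{weak}, where $b=b_0(\delta\tau)^{2/3}$ and $b_0=b_0(\xi_-)$ is small. Then $\div\varphi_T+\e\varphi_r'=\iota\e\psi(w-w^\perp)$, so the pressure contributes $\iota\psi PW$. By \eqref{Z},
\[
-\int\psi(u',Z)=-\int(Z'+Z,(\psi Z)')=\int\Big[-\psi\|Z'\|^2+\tfrac12(\psi''-\psi')\|Z\|^2\Big].
\]
Also $D_*(\phi u)=\phi Du+\e\psi u\otimes e_r$, and the nonlinear term tested with $\phi u$ equals $-\kappa\e\int\tau\psi(|u|^2,w)$. This accounts for the left side of \eqref{wen}. By \eqref{lady}, \eqref{Z} and Lemma \ref{corrector}, the remaining terms are bounded by $C(|\psi|+|\psi'|)$ times
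\begin{align*}
&\e\tau\|u\|\|Du\|(1+\sqrt N\|u\|)&&\text{(terms carrying a factor $\e$)},\\
&b\|u\|\|\nb u\|&&\text{(from $(u,(\psi C_bZ)')$)},\\
&\tau b^{-1/2}\delta\|u\|\|Du\|&&\text{(the viscous term)},\\
&\tau[Z]\big(\|u\|\|\nb u\|+b^{1/2}\|\nb u\|^2\big)&&\text{(the nonlinear term)}.
\end{align*}
On unit intervals in $\xi\ge\xi_-$ we have $\int\cE\le Ce^{2\beta\xi}$. Apply $\sup\|z\|^2\le C\int(\|z\|^2+\|z\|\|z'\|)$ to $u$ and to $Z$, and use Lemma \ref{geom}(ii). This gives
\begin{equation}\label{sup}
\|u\|\le C\e^{-1/2}\tau^{-1/4}e^{\beta\xi},\qquad[Z]\le C\delta^{1/2}\tau^{-1/4}e^{\beta\xi}.
\end{equation}
Each of the four errors is therefore at most $C\delta^{1/2}\tau^{1/12}e^{\beta\xi}\cE\le C\delta^{1/2}e^{-\xi/7}\cE$.
\end{proof}

\begin{corollary}\label{tail}
For large $N$, truncated solutions with $S\le S_0$ satisfy
\begin{equation}\label{morrey}
\sup_{\xi\ge0}\int_\xi^{\xi+1}\|u\|^2+\int_0^\infty\tau\|Du\|^2d\xi\le C(S_0).
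\end{equation}
Their functions $W$ are uniformly bounded and lie in a compact subset of $X$ independent of $N$ and $T$.
\end{corollary}

\begin{proof}
Take $\iota=0$. By \eqref{Z} and an integration by parts, the integral of the first four terms in \eqref{wen} equals that of
\[
-\tfrac12\phi'(\|u\|^2-\|Qu_T\|^2)+(\phi-\tfrac32\phi')\|Z'\|^2+\tfrac12(\phi'''-\phi'')\|Z\|^2+2\tau\phi\|Du\|^2.
\]
Let $\phi=e^\xi$ for $\xi\le0$ and $\phi=(1+e^{\beta(\xi-\xi_2)})^{-1}$ for $\xi\ge1$, where $\xi_2\ge1$. For $\xi\ge1$ we have $\phi'<0$ and $|\phi'''-\phi''|\le(\beta+\beta^2)|\phi'|\le\frac12\Lambda_1|\phi'|$. Moreover $\|u\|^2-\|Qu_T\|^2\ge\|w\|^2\ge\Lambda_1\|Z\|^2$. So the integrand there is at least $c|\phi'|\|u\|^2+2\tau\phi\|Du\|^2$. All other contributions are bounded by $C(S_0)$, uniformly in $\xi_2$. This proves \eqref{morrey}. The last assertion follows from $W'+W=q$, \eqref{morrey}, and
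\begin{equation}\label{left}
\int_{-\infty}^0e^{-\xi}(W^2+q^2)\,d\xi\le C\int_{-\infty}^0e^\xi\tau\|\nb u\|^2d\xi\le CS^2.\qedhere
\end{equation}
\end{proof}

\begin{theorem}[The narrow limit]\label{limit}
Consider truncated solutions with $S\le S_0$, along a sequence with $N,T\to\infty$ and either $\kappa=1$ or $\kappa\to0$. Along a subsequence, $(A,W,\la)$ converges to a solution of \eqref{loop} with bounded $W$, for the Navier-Stokes or the Stokes law respectively. If the limit is $0$, then $S\to0$. If the limit has norm at most $S_1$, then $\limsup S\le C_1$, where $C_1$ is independent of $S_0$.
\end{theorem}

\begin{proof}
A subscript $N$ distinguishes the scalar quantities along the sequence from their limits. The curvature of the sphere contributes only errors $o(1)$. By Corollary \ref{tail} we may assume that $\la_N\to\la$, $W_N\to W$ in $X$, and $q_N\rightharpoonup q=W'+W$ in $L^2_{loc}$. By \eqref{left}, $W=o(\tau^{-1/4})$ at $-\infty$.

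\emph{Step 1. The pressure.} Let $g$ have mean zero and $\|g\|\le C\e$. By Lemma \ref{geom}, the field $Y=\nb\Delta^{-1}g^\perp$ has $\|Y\|_{H^1}+[Y]\le CN^{-1/2}$. Test \eqref{weak} with $\phi(\xi)(Y-C_bY)$, with $b$ fixed. By \eqref{lady} and \eqref{sup},
\begin{equation}\label{press}
(\sP,g)-(e,g)P_N\to0\quad\text{in }H^{-1}_{loc}(\R).
\end{equation}
The same test with $Y=\nb\Delta^{-1}(\e^2e)$ shows that $P_N$ is bounded in $H^{-1}_{loc}$. Let $P$ be a weak limit.

\emph{Step 2. The reservoirs.} Let $\chi$ be a mirror symmetric cutoff supported in $\Sigma_\pm$, equal to $1$ except within bounded distance of the sides of the squares. Put $V_{j,N}=-\e(w,\chi e_0\zeta_j)$, which is bounded in $L^2_{loc}$. Test \eqref{weak} with $\phi(\xi)\e\chi e_0\zeta_je_r$. This field is $O(\e N)$ in $C^1$, so the nonlinear term tends to zero. By \eqref{press} with $g=\e^2\chi e_0\zeta_j$,
\[
V_{j,N}'+2\mu_j\tau V_{j,N}=a(P_N+\la_Nf)'+o(1)\quad\text{in }H^{-2}_{loc}.
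\]
The case $j=1$ shows that $P_N\to P$ strongly in $H^{-1}_{loc}$. Since $W_N$ is bounded in $H^1_{loc}$, $P_NW_N\to PW$ in distributions. The weak limits $V_j$ satisfy \eqref{modes}, because $\sum c_j\zeta_j=1$ in $L^2$, and their growth at $-\infty$ is controlled as in \eqref{left}. Hence the last three equations of \eqref{loop} hold, $P\in H^1_{loc}$, and $p=P/2\tau=o(\tau^{-1/4})$. It remains to identify $q$.

\emph{Step 3. A comparison flow.} Let $u^*$ solve \eqref{planar}, or its Stokes version, with this $p$. Write the force as $ph$, call the corresponding pressure $\pi^*$, and let $q^*=\mathcal Q[p]$. Define $\tilde v\in H^1_0(\Sigma)$ as the sum of $q^*\zeta$ and of $u^*-q^*\zeta^0$, with the stream function of the latter cut off in the two end periods. The cutoff is taken constant near each hole. Then
\[
\div\tilde v=q^*g_0,\qquad[\tilde v]\le C\nu(t),
\]
where $\nu(t)$ is the $H^1$ norm of $u^*(t)$ on a period. The part of $\|\tilde v\|_{H^1}$ outside the channel tends to zero. Also put
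\[
\tilde w=-\frac\e a\chi e_0\sum c_jV_j\zeta_j,\qquad\tilde u=\tilde v+\tilde we_r,\qquad z=u-\tilde u.
\]

The following limits hold in distributions in $\xi$. By Step 2, $(w,\tilde w)$ and $\|\tilde w\|^2$ tend to $2E_B$, while $(\nb w,\nb\tilde w)$ and $\|\nb\tilde w\|^2$ tend to $a^{-1}\sum c_j\mu_jV_j^2$. Lemma \ref{energy} with $\iota=1$, and the energy equality for $u^*$, give
\begin{align}
(\tfrac12\|u\|^2+\|Z'\|^2)'+\|Z'\|^2+2\tau\|Du\|^2&\to Pq+(P+\la f)'W,\label{E1}\\
(\tfrac12\|\tilde v\|^2)'+2\tau\|\nb\tilde v\|^2&\to Pq^*.\label{E2}
\end{align}

Next test \eqref{weak} with $\phi\tilde v$. By \eqref{press} the pressure contributes $Pq^*$, and by \eqref{sup} the terms carrying a factor $\e$ disappear. On the other hand, Lemma \ref{geom} shows that $\tilde v$ solves the two-dimensional equations on $\Sigma$ with force $-p\nb e$ and with pressure $\pi^*$, cut off at the ends, up to an error $o(1)$ in $L^2_{loc}H^{-1}(\Sigma)$. Test this equation with $\phi u_T$. Terms in which $\div z_T=-\e(w'+w)-q^*g_0$ is paired with $\pi^*$ or $|\tilde v|^2$ tend to zero. Indeed $\e w'$ is bounded in $L^2_{loc}$, so we may mollify the periodic functions in time and then integrate by parts. Finally,
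\[
(\tilde v\cdot\nb\tilde v,u_T)-(u_T\cdot\nb\tilde v,u_T)=-(z_T\cdot\nb\tilde v,z_T)+\tfrac12(\div z_T,|\tilde v|^2).
\]
Adding the two tested equations, we obtain
\begin{equation}\label{E3}
(u,\tilde v)'+4\tau(Du,\nb\tilde v)-2\kappa\tau(z_T\cdot\nb\tilde v,z_T)\to P(q+q^*).
\end{equation}

\emph{Step 4. Relative energy.} Let $\mathsf m_0,\mathsf m_1,\mathsf m_2$ be weak limits, as measures in $\xi$, of $\|z\|^2$, $\|Du-\nb\tilde u\|^2$ and $\|Z'\|^2$. By \eqref{lady}, $\mathsf m_0\le C\mathsf m_1$. Since $Z\to0$ and $Q\tilde v=q^*\nb\Delta^{-1}g_0^\perp\to0$, \eqref{Z} gives $\mathsf m_2\le\mathsf m_0$. Add \eqref{E1} and \eqref{E2}, and subtract \eqref{E3} and \eqref{EB}. With \eqref{lady} we get
\[
(\tfrac12\mathsf m_0+\mathsf m_2)'+\tau\mathsf m_1\le C\tau\nu^2\mathsf m_0.
\]
So $\mathsf H=\frac12\mathsf m_0+\mathsf m_2$ is a function locally of bounded variation, and $\pd_t\mathsf H\le(C\nu^2-c)\mathsf H$. Since $\nu(-\infty)=0$ and $\int_{-\infty}^0e^\xi\mathsf H\,d\xi<\infty$, it follows that $\mathsf H=0$, and then $\mathsf m_1=0$. Hence $q=q^*$, and the limit solves \eqref{loop}.

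On bounded intervals, $\int\cE$ now converges to the corresponding integral for the limit. If the limit has norm at most $S_1$, then Lemma \ref{apriori}, \eqref{EB} and the energy equality for $u^*$ bound this integral by $C(S_1)(|A|+\la)^2e^{\beta\xi}$ on each unit interval in a fixed half line $\xi\ge\xi_-$. The contribution of large $\xi$ to $S^2$ is uniformly small by \eqref{morrey}. For the remaining part, fix $\xi_-<-1$ so that $2\tau\|Du\|^2-\frac12\|u\|^2\ge\cE$ for $\xi\le\xi_-$. Apply Lemma \ref{energy} with $\iota=1$, $\phi=e^\xi$ for $\xi\le\xi_-$, and $\phi=0$ for $\xi\ge\xi_-+1$. It gives $\limsup\int_{-\infty}^{\xi_-}e^\xi\cE\le CA^2$. Altogether $\limsup S\le C(S_1)(|A|+\la)$.
\end{proof}

\section{Backward self-similar solutions to Navier-Stokes equations}

\begin{proof}[Proof of Theorem \ref{main}]
\emph{Step 1. The zero solution is isolated.} The Stokes law has the form $q=k*p$ with $k(t)=(e^{-t\mathcal A}h,h)>0$, where $\mathcal A$ is the Stokes operator of the channel. Consider a solution of \eqref{loop} for this law with $\la=0$ and $A>0$. By Lemma \ref{apriori}, $P\ge0$ up to $\xi_0$. As long as $P\ge0$, we have $q,W,V\ge0$, and $aP-V$ increases from a nonnegative limit at $-\infty$. Hence $P\ge0$ everywhere and $P\ge c>0$ for large $\xi$. Then $q\to\infty$ and $W$ is unbounded. By linearity, the only solution with $\la=0$ and bounded $W$ is zero.

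It follows that there is $c_2>0$ such that, for all large $N$ and $T$, there is no nonzero truncated solution with $\la=0$ and either $\kappa=0$, or $\kappa=1$ and $S\le c_2$. Otherwise, dividing by $S$, we would get a sequence with $S=1$ and $\kappa\to0$, contrary to Theorem \ref{limit}.

\emph{Step 2. A continuum of truncated solutions.} Let $\kappa=1$. For fixed $N$ and $T$, the truncated problem is a steady Navier-Stokes system with lower order terms in a bounded Lipschitz domain. It is thus a fixed point problem for a compact map on the divergence free fields in $H^1_0$, and $S$ is a norm on the pairs $(u,\la)$. By Step 1, the solution $u=0$ at $\la=0$ is nondegenerate, so its index is $\pm1$. Let $\mathcal C$ be its connected component in the set of solutions with $\la\ge0$. By the Leray-Schauder continuation principle (see \cite{Rab}), $\mathcal C$ is unbounded or contains a second solution with $\la=0$.

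Fix $S_0>C_1$. We claim that $S<S_0$ on $\mathcal C$ for all large $N$ and $T$. If not, along a sequence $N,T\to\infty$ there are subcontinua in $\{S\le S_0\}$ joining $0$ to $\{S=S_0\}$. Their images under $(u,\la)\mapsto(A,W,\la)$ are continua. By Theorem \ref{limit}, the limit points of these images form a continuum of solutions of \eqref{loop} containing $0$. By Theorem \ref{channel} it lies in the ball of radius $S_1$. Applying Theorem \ref{limit} to the endpoints gives $S_0\le C_1$, a contradiction.

So for all large $N$ and $T$ there is a truncated solution with $\la=0$ and $c_2\le S\le S_0$. These solutions satisfy $\|W\|_X\ge c_3>0$ for large $N$ and $T$. Indeed, a limit with $W=0$ has $q=0$. The energy equality for \eqref{planar} then gives $u^*=0$ and $P=0$, and so $S\to0$.

\emph{Step 3. Removing the truncation.} Fix $N$ large enough for Steps 1 and 2, and so that a rotation of $G$ lies in the given cap. Let $T\to\infty$. A subsequence converges weakly in $H^1_{loc}$ to a solution of \eqref{Leray} in $K$ which satisfies \eqref{morrey} and $\int_{-\infty}^0e^\xi\cE\,d\xi<\infty$. The latter means that $U\in H^1$ near the vertex. By Corollary \ref{tail} the functions $W$ converge in $X$, so $U\ne0$. Standard regularity for the steady equations gives $U,\Pi\in C^\infty(\overline K\setminus\{0\})$. Lemma \ref{pointwise} below completes the proof.
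\end{proof}

\section{Appendix: Pointwise bounds for the profile}

We use two known results. The first is the $\varepsilon$-regularity criterion, in the interior \cite{CKN} and at a smooth no-slip boundary \cite{SSS}. If a suitable weak solution satisfies $\rho^{-2}\int_{Q_\rho}(|v|^3+|\pi|^{3/2})\to0$ as $\rho\to0$, where $Q_\rho$ are the backward parabolic cylinders at a point intersected with the domain, then $v$ is bounded in some $Q_\rho$.

The second concerns the steady Stokes system with the no-slip condition in a cone whose cross-section is smooth and lies in a half sphere. Its operator pencil has no eigenvalue with real part in $[-\frac12,1)$ \cite[Chapter 5]{KMR}. Consequently \cite{MP}, an $H^1$ solution with force in $L^q$, $\frac32\le q\le2$, belongs to $W^{2,q}$ near the vertex.

\begin{lemma}\label{pointwise}
The profile constructed in Section 5 satisfies \eqref{decay} and $\nb U\in L^2(K)$.
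\end{lemma}

\begin{proof}
Near the vertex $U\cdot\nb U\in L^{3/2}$. So $U\in W^{2,3/2}$, hence $U\cdot\nb U\in L^2$ and $U\in W^{2,2}\subset L^\infty$. It remains to treat large $\xi$.

Constants may now depend on $N$. Norms with a subscript $j$ are taken on $\Sigma\times(j-1,j+1)$, where $\tau\asymp e^{-2j}$. A star denotes the maximum over a bounded number of neighbouring indices. By \eqref{morrey},
\[
\|u\|_{L^2_j}\le C,\qquad d_j:=\big(e^{-j}\|Du\|_{L^2_j}\big)^*\to0.
\]
By elliptic regularity, all local Sobolev norms of $u$ grow at most exponentially in $j$. Since $\Sigma$ is two-dimensional, we have the parabolic embedding
\begin{equation}\label{emb}
\|z\|_{L^4}^2\le C\|z\|_{H^{1/2}_\xi L^2_x}\|z\|_{L^2_\xi H^1_x}.
\end{equation}

\emph{Step 1. Smallness in $L^4$.} Let $\chi_j$ be translates of a cutoff in $\xi$, equal to $1$ on $(j-1,j+1)$, and put $X_j=\|\chi_ju\|_{H^{1/2}_\xi L^2_x}$. By \eqref{emb}, $\sqrt\tau\|u\|_{L^4_j}^2\le Cd_jX_j$. Ne\v cas's inequality then bounds $\sP$ modulo constants by $C(1+X_j^*)$, in $L^2$ of the support of $\chi_j$. Following Kaplan \cite{Kap}, test \eqref{weak} with $\varphi=\chi_j\mathcal H(\chi_ju)$, where $\mathcal H$ is the Hilbert transform in $\xi$. The first term controls $X_j^2$ up to a constant, and by \eqref{div}, $\div\varphi_T+\e\varphi_r'$ is bounded in $L^2$. We get $X_j^2\le C(1+X_j^*)$. If $X_j$ were unbounded it would grow doubly exponentially. So it is bounded, and $\sqrt\tau\|u\|_{L^4_j}^2\le Cd_j$.

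\emph{Step 2. Second derivatives.} Put
\[
\mathcal F_j=\|u'\|_{L^2_j}^2+e^{-2j}\|Du\|_{L^2_j}^2,\qquad\mathcal G_j=\mathcal F_j+e^{-4j}\|u\|_{H^2_j}^2.
\]
Subtracting from $u$ its mean in $\xi$ and interpolating, we bound $\|Du\|_{H^{1/2}_\xi L^2_x}^2$ on the $j$th cylinder by $C\mathcal G_j/\tau$. By \eqref{emb}, $\|Du\|_{L^4_j}^2\le C\tau^{-3/2}\mathcal G_j$. Step 1 and the local $H^2$ estimate for the steady Stokes system give
\begin{equation}\label{H2}
\tau^2\big\||u||Du|\big\|_{L^2_j}^2\le Cd_j\mathcal G_j,\qquad\mathcal G_j\le C\mathcal F_j^*+o(1)\mathcal G_j^*.
\end{equation}

\emph{Step 3. Decay of $u'$.} Take $\iota=0$, and multiply the strong form of \eqref{weak} by $\phi u'-\psi Z'$, where $\psi=\phi'-\phi$. This field is tangent to the boundary and annihilates the pressure. Note that $\|Z'\|_{H^1}+\|Z''\|\le C\|u'\|$. The viscous term paired with $\psi Z'$ is therefore $O(\tau^{1/4})\mathcal G_j$, after an integration by parts and the trace inequality. By \eqref{H2} the nonlinear term is $o(1)\mathcal G_j$. Hence
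\begin{equation}\label{diff}
\int\Big[\phi\|u'\|^2+(\psi-\tfrac12\psi')\|Z'\|^2+(2\phi-\phi')\tau\|Du\|^2\Big]d\xi\le\sum_jo(1)\,\|\phi\|_{C^2(j-1,j+1)}\mathcal G_j,
\end{equation}
where $o(1)\to0$ as $j\to\infty$. With $\phi=\chi_j$, \eqref{H2} and $\|Z'\|\le C\|u\|$ give $\mathcal G_j\le C+o(1)\mathcal G_j^*$. Since $\mathcal G_j$ grows at most exponentially, it is bounded.

Now let $\phi$ vanish for $\xi\le0$ and be positive for $\xi\ge1$, with $\alpha=\phi'/\phi\in[-\beta,\frac95]$ and $\alpha'$ bounded there. Assume $\alpha=-\beta$ near infinity, so that \eqref{diff} applies. Put $Y=\sqrt\phi\,Z'$. Since $Qu_T'=-Z''-Z'$, the first two terms in \eqref{diff} equal, up to a fixed contribution from $\xi\le1$,
\[
\int_1^\infty\Big[\|Y'\|^2+\tfrac\alpha2\big(1-\tfrac\alpha2\big)\|Y\|^2+\phi\big(\|u'\|^2-\|Qu_T'\|^2\big)\Big]d\xi.
\]
This is at least $c\int_1^\infty\phi\|u'\|^2$, because $\|w'\|^2\ge\Lambda_1\|Z'\|^2$ and $\beta\le\Lambda_1/2$. With \eqref{H2} we absorb the right side of \eqref{diff} for large $j$, and obtain $\sum\phi(j)\mathcal G_j\le C$. Taking $\alpha=\frac95$ on longer and longer intervals, we conclude that $\mathcal G_j\le Ce^{-9j/5}$. In particular $\int e^\xi\tau\|Du\|^2d\xi<\infty$, that is, $\nb U\in L^2(K)$.

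\emph{Step 4. Regularity at $t=0$.} On a fixed neighbourhood of $\overline\Sigma$ in $\overline K$, Step 3 says that, as $t\to0$,
\[
\|v\|_{L^2}\le C,\qquad\|v\|_{H^1}\le C\tau^{-1/20},\qquad\|\pd_tv\|_{L^2}+\|v\|_{H^2}+\|\nb\pi\|_{L^2}\le C\tau^{-11/20}.
\]
Normalize $\pi$ to have mean zero there. Then $v$ is a suitable weak solution up to $t=0$. By the embedding $H^1\subset L^6$, at every point of $\overline\Sigma\times\{0\}$,
\[
\rho^{-2}\int_{Q_\rho}(|v|^3+|\pi|^{3/2})\le C(\rho^{6/5}+\rho^{3/5})\to0.
\]
So $v$ is bounded on $\Sigma\times(-1,0)$. This means that $|U(y)|\le C/|y|$ for large $|y|$.
\end{proof}

\end{document}
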